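\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ext}{\operatorname{Ext}^2}
\newcommand{\Sym}{\operatorname{Sym}^2}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\deto}{\operatorname{det}_o}
\newcommand{\dete}{\operatorname{det}_e}
\newcommand{\detV}[1]{\operatorname{det}_{V_{#1}}}
\newcommand{\wt}{\widetilde}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}\ }{\hfill$\square$\par\medskip}

\begin{document}

\title[$GL(2)$ Twists of Exterior Square $L$-functions]{Pairings of Mirabolic Series and $GL(2)$ Twists of Exterior Square $L$-functions}
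\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L$-function of degree $n(n-1)$ obtained by twisting the exterior square of a cusp form on $GL(n)$ by a cusp form on $GL(2)$. For every $n$, we prove that it is entire and satisfies Langlands' functional equation when the first form is a Maass form over $\Q$ of any level and the second is a holomorphic eigenform of level one. For $n\ge 8$ these $L$-functions are not on the Langlands--Shahidi list. We also continue the corresponding twists of the symmetric square meromorphically. The proof pairs two mirabolic series built from characters which are not automorphic, and replaces Poisson summation by Voronoi summation over totally real fields.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Rankin and Selberg, the usual way to continue an Euler product has been to find it in an integral against an Eisenstein series, or in the Fourier coefficients of one. The exterior square $L$-function of a cuspidal representation $\pi$ of $GL(n)$ can be found in both ways \cite{BF,JSext,Sha}. Miller and Schmid developed the mirabolic Eisenstein distributions and their pairings in \cite{MS1}, and used them in \cite{MS2} to prove that over $\Q$ this $L$-function and its twists by Dirichlet characters have no poles outside $s=0,1$.

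Langlands' conjectures predict that $\Ext\pi$ is itself automorphic, and hence that its twists by cusp forms of higher rank are equally well behaved. Such twists are the input to the converse theorem, and gave the functorial lift for $n=4$ \cite{Kim}. In general the known methods stop already at twists by a cusp form $\tau$ on $GL(2)$. The function $L(s,\Ext\pi\otimes\tau)$ appears in Eisenstein series on $D_5$, $E_6$, $E_7$ and $E_8$ when $n=4,5,6,7$ \cite{Sha}, and it has integral representations in low rank; see for instance \cite{CG}. When $n\ge 8$ the required Dynkin diagram is no longer of finite type, and we know of no earlier analytic continuation for a general $\pi$. For $L(s,\Sym\pi\otimes\tau)$ the list ends at $n=3$, with $F_4$.

In this paper we treat all $n$ when $\pi$ is a Maass form and $\tau$ is holomorphic. If $\tau$ has level one, the completed $L$-function of $\Ext\pi\otimes\tau$ is entire and satisfies its functional equation, with Langlands' factors at every place (theorem~\ref{main}). For a wider class of newforms $\tau$ we prove that the partial $L$-function is entire, and that the partial $L$-function of $\Sym\pi\otimes\tau$ is meromorphic (theorem~\ref{partial}). The method as it stands does not cover twists by Maass forms, nor representations $\pi$ whose archimedean component involves discrete series, and it does not produce the functorial lift.

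The idea is to treat $\tau$ as though it were an Eisenstein series. Each local component of $\tau$ comes from a pair of characters. Multiplying these together gives two characters $\eta_1,\eta_2$ of the ideles, which are not trivial on $\Q^*$. We insert each of them into the mirabolic series of the Bump--Friedberg integral. The unfolding of that integral and its functional equation are a succession of Poisson summations, and every one of these now fails. However, we pair the two series with each other, as in a relative trace formula, and the Poisson summations then occur two at a time. Each such pair turns out to be the Voronoi formula for the base change of $\tau$ to an \'etale algebra. A positivity condition at the real place forces all these algebras to be totally real, and for them base change is a theorem of Dieulefait \cite{Die}.

Several ingredients have precedents. The description of unfolding by Fourier transforms follows Sakellaridis and Venkatesh \cite{SV}. W.~Zhang studied partial Fourier transforms of the closely related Jacquet--Rallis orbital integrals \cite{Z1}, and related their sums over a fixed characteristic polynomial to Hilbert modular forms \cite{Z2}; there the characters are automorphic. Functional equations on $GL(2)$ were derived from the Kuznetsov formula by Herman \cite{Her} and Li \cite{Li}. Our treatment of singular Kloosterman integrals rests on Jacquet's inversion formula \cite{Jac,AG}.

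Section~\ref{sec:L} contains the precise statements. Section~\ref{sec:sum} proves the summation formula, and section~\ref{sec:pair} applies it repeatedly to the pairing. The theorems are deduced in section~\ref{sec:cont}. Two lemmas on $GL(n,\R)$ are proved in an appendix.

\section{Twisted Exterior Square $L$-functions}\label{sec:L}

In this section we state the results and recall what is needed about base change. Let $\A$ be the adeles of $\Q$, let $\psi$ be the standard character of $\Q\backslash\A$, and let $G=GL(n)$ with $n\ge2$. We say that a unitary cuspidal representation $\pi$ of $G(\A)$ is of {\it Maass type} if, in the isobaric notation of \cite[Appendix]{MS1},
\begin{equation}\label{maass}
\pi_\infty=\sgn^{\delta_1}[\lambda_1]\boxplus\cdots\boxplus\sgn^{\delta_n}[\lambda_n],
\quad\text{with $\delta_i=\delta_j$ whenever $\lambda_i=\lambda_j$.}
\end{equation}
Here $\delta_j\in\Z/2\Z$, and $|\operatorname{Re}\lambda_j|<\frac12$ by unitarity. Condition (\ref{maass}) holds whenever $\pi_\infty$ is spherical. Nothing is assumed at the finite places.

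Let $\tau$ be the unitary cuspidal representation of $GL(2,\A)$ generated by a holomorphic newform of weight $k\ge2$. We assume throughout that
\begin{equation}\label{ps}
\text{$\tau_p$ is a principal series representation for every prime $p$.}
\end{equation}
This is the case if the level is one, and more generally if the nebentypus is primitive modulo the level.

Local $L$-, $\varepsilon$- and $\gamma$-factors are defined by the local Langlands correspondence. We write $\Lambda$ for the Euler product over all places, and $L^S$ for the product over the places outside a finite set $S$. The archimedean factor of $\Lambda(s,\Ext\pi\otimes\tau)$ is
\begin{equation}\label{gamma}
\prod_{i<j}\Gamma_\C\bigl(s+\lambda_i+\lambda_j+\tfrac{k-1}2\bigr),
\end{equation}
where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s)=\Gamma_\R(s)\Gamma_\R(s+1)$.

\begin{thm}\label{main}
Let $\pi$ be of Maass type, and let $\tau$ have level one. Then $\Lambda(s,\Ext\pi\otimes\tau)$ extends to an entire function which is bounded in vertical strips, and
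\[
\Lambda(s,\Ext\pi\otimes\tau)=\varepsilon(s,\Ext\pi\otimes\tau)\,\Lambda(1-s,\Ext\wt\pi\otimes\wt\tau).
\]
\end{thm}

\begin{thm}\label{partial}
Let $\pi$ be of Maass type, let $\tau$ satisfy {\rm(\ref{ps})}, and let $S$ contain $\infty$ and the primes at which $\pi$ or $\tau$ ramifies. Then $L^S(s,\Ext\pi\otimes\tau)$ is entire, and $L^S(s,\Sym\pi\otimes\tau)$ extends meromorphically to $\C$.
\end{thm}

For each prime choose quasicharacters with $\tau_p=\eta_{1,p}\boxplus\eta_{2,p}$. The discrete series $\tau_\infty=D_k$ is a constituent of the representation induced from $\eta_{1,\infty}=\sgn^k|\cdot|^{(k-1)/2}$ and $\eta_{2,\infty}=|\cdot|^{-(k-1)/2}$. At every place $v$, and for every quasicharacter $\mu$, one has \cite{JL}
\begin{equation}\label{mult}
\gamma(s,\tau_v\otimes\mu,\psi_v)=\gamma(s,\eta_{1,v}\mu,\psi_v)\,\gamma(s,\eta_{2,v}\mu,\psi_v).
\end{equation}
Set $\eta_i=\prod_v\eta_{i,v}$. These are quasicharacters of $\A^*$, and $|\eta_{i,p}(p)|^{\pm1}\le p^{1/2}$. Their product is the central character of $\tau$, so
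\begin{equation}\label{prod}
\eta_1(r)\,\eta_2(r)=1\qquad(r\in\Q^*).
\end{equation}

Dieulefait \cite[Theorem~1.2]{Die} proved that a newform of weight $k\ge2$ has a base change to any totally real number field $E$, Galois or not. In other words, there is a cuspidal Hilbert newform $\tau_E$ whose Galois representations are the restrictions of those of $\tau$. Its archimedean components are $D_k$. By local-global compatibility \cite{Car,Tay}, its finite components are induced from the local components of $\eta_1\circ\Nm_{E/\Q}$ and $\eta_2\circ\Nm_{E/\Q}$. Hence, by \cite{JL}, for every Hecke character $\mu$ of $E$,
\begin{equation}\label{bc}
\begin{gathered}
\text{$\Lambda(s,\tau_E\otimes\mu)$ is entire and bounded in vertical strips,}\\
\text{and it equals }\varepsilon(s,\tau_E\otimes\mu)\,\Lambda(1-s,\wt\tau_E\otimes\mu^{-1}).
\end{gathered}
\end{equation}
All of this applies equally to $\wt\tau$ and the characters $\eta_i^{-1}$.

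\section{A Summation Formula for Orbital Integrals}\label{sec:sum}

We now describe the spaces on which the pairing will be computed, and turn (\ref{bc}) into a summation formula on them. For $1\le j\le n$ embed $G_j=GL(j)$ in the top left corner of $G$. We split matrices into blocks $y_{oo},y_{oe},y_{eo},y_{ee}$ according to the parities of the row and column indices. Let
\[
M_j=\{m\in G_j\mid m_{oe}=0,\ m_{eo}=0\},\qquad \deto m=\det m_{oo},\quad\dete m=\det m_{ee}.
\]
Let $V_j$ be the space of row vectors of length $j$ supported on the indices congruent to $j$ modulo $2$, and $V_j^*$ the corresponding space of columns. The last basis vector $e_j$ lies in $V_j$. The group $M_j^2$ acts on the right on $Y_j=G_j\times V_j^2$ and on $Y_j^*=G_j\times (V_j^*)^2$ by
\begin{equation}\label{action}
\begin{aligned}
(y,v_1,v_2)\cdot m&=(m_1^\top ym_2,\ v_1m_1,\ v_2m_2),\\
(y,b_1,b_2)\cdot m&=(m_1^\top ym_2,\ m_1^{-1}b_1,\ m_2^{-1}b_2).
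\end{aligned}
\end{equation}

This action conjugates the matrix $A(y)=(y^{-1})_{ee}\,y_{ee}$. Call $y$ {\it regular} if the eigenvalues of $A(y)$ are distinct and different from $0$ and $1$. Let $y$ be regular, over a field $F$ of characteristic zero. Then $y_{oo}$ and $y_{ee}$ are invertible, so we may move both to the identity. After this, $\alpha=y_{eo}y_{oe}=1-A(y)^{-1}$ is invertible with distinct eigenvalues, and the odd coordinate space is the direct sum of the image of $y_{oe}$ and the kernel of $y_{eo}$. Thus the characteristic polynomial of $A(y)$ determines the $M_j(F)^2$-orbit of $y$. In particular this orbit is closed.

Put $E'=F[\alpha]$. Let $E=E'$ if $j$ is even, and $E=E'\times F$ if $j$ is odd. Identify the odd coordinate space with $E$ and the even one with $E'$. The orbit of $y$ then contains the symmetric bilinear form
\begin{equation}\label{normal}
\bigl((o,e),(o',e')\bigr)\longmapsto \Tr_E(oo')+\Tr_{E'}(oe'+eo'+\alpha^{-1}ee'),
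\end{equation}
whose stabilizer is $\{(z,z^{-1})\mid z\in E^*\}$. Note that $\deto z=\Nm z$. For this representative we have $V_j^*=E$, and we identify $V_j$ with $E$ by the trace form. A triple in $Y_j$ or $Y_j^*$ is {\it regular} if $y$ is regular and both vectors correspond to units of $E$.

The regular triples in $Y_j$ are those at which the invariant regular function
\begin{equation}\label{Delta}
\Delta=\det A\cdot\det(1-A)\cdot\operatorname{disc}A\cdot
\det\bigl(v_2A_V^{\,i+l}\,y^{-1}v_1^\top\bigr)_{0\le i,l<\dim V_j}
\end{equation}
is nonzero. Here $A_V$ is formed like $A$ from the blocks of the parity of $j$; in the model (\ref{normal}) it is multiplication by a generator of $E$. For $Y_j^*$ the entries of the last determinant are $b_1^\top yA_V^{\,i+l}b_2$. Let $\mathcal B$ be the smooth variety of pairs consisting of the characteristic polynomial of a regular $y$ and an element $a\in E^*$. Using a power basis in (\ref{normal}), and the vectors $(a,1)$, we obtain a map from $\mathcal B\times M_j^2$ to the regular locus. It is bijective over every $F$, and hence an isomorphism.

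There is a unique function $D$ on the regular triples such that
\begin{equation}\label{D}
D(x\cdot m)=D(x)\,\frac{\deto m_1}{\deto m_2}\,,
\end{equation}
and such that $D=\Nm(v_1/v_2)$, respectively $D=\Nm(b_2/b_1)$, when $y$ is the form (\ref{normal}). Indeed, these formulas are compatible with the action of the stabilizer. Transposing $y$ and exchanging the two vectors inverts $D$. We call a triple {\it symmetric} if it is fixed by this operation. Since the action is free, two symmetric regular triples in one orbit differ by an element with $m_1=m_2$. Over the algebraic closure every regular orbit contains a symmetric triple with $y$ as in (\ref{normal}), so $D=1$ at all symmetric regular triples.

A real regular triple is {\it positive} if its orbit contains a symmetric triple with $y$ positive definite. By the singular value decomposition of $y_{oe}$, this means that $E$ is a product of copies of $\R$, that $0<\alpha<1$, and that the product $a$ of the two vectors is totally positive. Therefore the positive triples form an open and closed subset of the regular ones. A rational triple is called positive if it is so over $\R$.

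For a column $\beta$ of length $j$ let $u(\beta)=\left(\begin{smallmatrix}I_j&\beta\\0&1\end{smallmatrix}\right)$. The spaces of successive sizes are related by the map $\rho:Y_j^*\times GL(1)\to Y_{j+1}$,
\begin{equation}\label{rho}
\rho(y,b_1,b_2;t)=\bigl(u(b_1)^\top\diag(y,t)\,u(b_2),\ e_{j+1},\ e_{j+1}\bigr).
\end{equation}

\begin{lem}\label{reindex}
Over any field, $\rho$ induces a bijection from $(Y_j^*/M_j^2)\times GL(1)$ onto the set of orbits in $Y_{j+1}$ with $v_2y^{-1}v_1^\top\ne0$. Over $\R$, this set contains all positive orbits, and $\rho(x;t)$ is positive if and only if $x$ is positive and $t>0$. In that case $D(\rho(x;t))=D(x)$.
\end{lem}

\begin{pf}
If $v_2y^{-1}v_1^\top\neq0$, move both vectors to $e_{j+1}$. The top left $j\times j$ block of $y$ is then invertible, so $y=u(\beta_1)^\top\diag(y',t)u(\beta_2)$ in a unique way. The stabilizer of $e_{j+1}$ in $M_{j+1}$ is generated by $M_j$ and the $u(\beta)$ for which $\beta$ has no component in $V_j^*$. This proves the first assertion. The same reduction shows that symmetric triples with $y>0$ and nonzero vectors correspond to symmetric triples with $y'>0$, together with $t>0$.

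It remains to compare regularity for such triples. We may take $y'=1+X$, where $X$ is symmetric and $X_{oo}=X_{ee}=0$. The eigenvalues of $X$ are plus and minus the singular values of $X_{oe}$, together with one additional $0$ if $j$ is odd. Hence $(1+X,b,b)$ is regular exactly when $b$ is a cyclic vector for $X$, and the same criterion holds in $Y_{j+1}$. Replacing $u(b)$ by $u((1-X)b)$ in (\ref{rho}) does not change the orbit. After rescaling the last coordinate, the matrix becomes $1+X'$ with
\[
X'=\begin{pmatrix}X&c\\c^\top&0\end{pmatrix},\qquad c\in\R_{>0}\cdot(1-X^2)\,b.
\]
Now $e_{j+1}$ is cyclic for $X'$ if and only if $c$ is cyclic for $X$. Since $1-X^2$ is invertible, this holds if and only if $b$ is cyclic. The statement about $D$ follows because $\rho$ is $M_j^2$-equivariant and preserves symmetry.
\end{pf}

Fix a character $\nu$ of $M_j(\A)$ which is a product of complex powers of $|\deto|$ and $|\dete|$, and put $\chi^i=(\eta_i\circ\deto)\,\nu$. For a Schwartz--Bruhat function $\Psi\in\Sc(Y_j(\A))$ and a regular rational triple $x$, define
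\begin{equation}\label{orb}
\begin{gathered}
O(\Psi,x)=\int_{M_j(\A)^2}\Psi(x\cdot m)\,\chi^1(m_1)\,\chi^2(m_2)\,dm,\\
\Sigma(\Psi)=\sum_{x}\eta_1(D(x))\,O(\Psi,x).
\end{gathered}
\end{equation}
The sum runs over the regular rational orbits. Its terms do not depend on the choice of representatives, by (\ref{prod}) and (\ref{D}). On $Y_j^*$ we make the same definitions with the characters $\chi^i\,|\detV{j}|^{-1}$, where $\detV{j}$ is the determinant on $V_j$. Adelic measures are products of local ones which give volume $1$ to the integral points, and we use the same notation for the local orbital integrals.

For an adelic point $x$ of an affine variety, let $\|x\|$ be the product over all places of the maximum of $1$ and the absolute values of its coordinates. For an invertible matrix or an idele, the coordinates include those of the inverse. The letter $C$ will denote exponents which do not depend on the rate of decay under discussion.

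Take the representatives $x$ in (\ref{orb}) from the section over $\mathcal B$. The coordinates of $x$ and $m$ are then polynomials in $x\cdot m$ and $\Delta(x)^{-1}$. The rational number $\Delta(x)=\Delta(x\cdot m)$ has the same height as its inverse, so
\begin{equation}\label{height}
\|x\|\,\|m\|\ll\|x\cdot m\|^{C}.
\end{equation}
The characters in (\ref{orb}) grow at most polynomially in the height, as do the number of rational points and the volume of the set of $m$ of bounded height. Thus (\ref{orb}) converges absolutely, and is bounded by a multiple of $\sup|\Psi(x)|\,\|x\|^{C}$.

Let
\[
\Psi^*(y,b_1,b_2)=\int_{V_j^2}\Psi(y,v_1,v_2)\,\psi(-v_1b_1-v_2b_2)\,dv_1\,dv_2.
\]
We call a Schwartz function on $Y_j(\R)$ or $Y_j^*(\R)$ {\it null} if all its regular orbital integrals vanish, and {\it positive} if they vanish at the regular triples which are not positive.

\begin{prop}[Summation Formula]\label{summation}
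A function $\Psi_\infty\in\Sc(Y_j(\R))$ is null, respectively positive, if and only if $\Psi_\infty^*$ is. If $\Psi=\prod_v\Psi_v$ and $\Psi_\infty$ is positive, then
\[
\Sigma(\Psi)=\Sigma(\Psi^*).
\]
\end{prop}

\begin{pf}
Fix a regular $y$ in the form (\ref{normal}), at first over a local field. Choose a cutoff function $\varrho$ on $M_j^2$ whose integral over each coset of the stabilizer $E^*$ is $1$, and set
\[
\varphi(v_1,v_2)=\int_{M_j^2}\varrho(m)\,\Psi\bigl((y,v_1,v_2)\cdot m\bigr)\,\chi^1(m_1)\chi^2(m_2)\,dm.
\]
Because the orbit of $y$ is closed, $\varrho$ can be chosen so that $\varphi\in\Sc(E^2)$. Over $\R$ one builds it from finitely many semialgebraic local sections of the orbit map and a tempered partition of unity \cite[\S2.2]{AG}. For rational $y$ and almost all $p$, the reduction to (\ref{normal}) works over $\Z_p$, and $\varphi$ may be taken to be the characteristic function of the integral points. The same construction applied to $\Psi^*$ gives the Fourier transform $\varphi^*$ of $\varphi$; this is the reason for the factor $|\detV{j}|^{-1}$.

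Write $\eta_i$ also for $\eta_i\circ\Nm$. For $a\in E^*$ put
\begin{equation}\label{W}
\begin{aligned}
W(a)&=\int_{E^*}\varphi(az,z^{-1})\,\eta_1(az)\,\eta_2(z^{-1})\,d^*z,\\
W^*(a)&=\int_{E^*}\varphi^*(az,z^{-1})\,\eta_1(az)^{-1}\,\eta_2(z^{-1})^{-1}\,d^*z.
\end{aligned}
\end{equation}
These are the values of $\eta_1(D)\,O(\Psi,\cdot)$ and $\eta_1(D)\,O(\Psi^*,\cdot)$ at $(y,a,1)$. Their Mellin transforms
\[
\mathcal M(\mu)=\int W(a)\,\mu(a)\,d^*a,\qquad \mathcal M^*(\mu)=\int W^*(a)\,\mu(a)^{-1}|a|\,d^*a
\]
are Tate integrals of $\varphi$ and $\varphi^*$ in two variables. If the Fourier transform is taken with the self-dual measure on $E$, Tate's functional equation gives
\begin{equation}\label{tate}
\mathcal M^*(\mu)=\gamma(0,\mu\eta_1,\overline\psi\circ\Tr)\,\gamma(0,\mu\eta_2,\overline\psi\circ\Tr)\,\mathcal M(\mu).
\end{equation}
Our measure differs from the self-dual one by a positive constant. For rational $y$ the product of these constants over all places is $1$.

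Now let the field be $\R$. By (\ref{tate}), $W=0$ if and only if $W^*=0$. If $E$ is a product of copies of $\R$, then $W$ is supported on totally positive elements exactly when $\mathcal M(\mu)$ is unchanged upon multiplying any component of $\mu$ by $\sgn$. The $\gamma$-factor in (\ref{tate}) has this invariance, by (\ref{mult}) and the isomorphism $D_k\otimes\sgn\simeq D_k$. This proves the first assertion.

The same invariance restricts the poles. As a function of one component $\sgn^\epsilon|\cdot|^s$ of $\mu$, the integral $\mathcal M$ is a holomorphic multiple of
\[
\Gamma_\R\bigl(s+\tfrac{k-1}2+\epsilon_1\bigr)\,\Gamma_\R\bigl(s-\tfrac{k-1}2+\epsilon_2\bigr),\qquad \epsilon_i\in\{0,1\},\quad\epsilon_1+\epsilon_2\equiv k \pmod 2.
\]
The two arguments differ by an odd integer, so the poles are simple. Those to the right of $-\frac{k-1}2$ come from the second factor, and the two values of $\epsilon$ give disjoint sets of them. If $\Psi_\infty$ is positive they therefore do not occur, and $\mathcal M$ is an entire multiple of the product of the factors $\Gamma_\C(s+\frac{k-1}2)$. The same holds for $\mathcal M^*$, with $1-s$ in place of $s$.

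Finally let $y$ be rational, and define (\ref{W}) on $\A_E^*$. We must show that
\begin{equation}\label{voronoi}
\sum_{a\in E^*}W(a)=\sum_{a\in E^*}W^*(a).
\end{equation}
If $E$ is not a product of totally real fields, both sides vanish term by term. Otherwise let $\mu$ range over the quasicharacters of $E^*\backslash\A_E^*$. By the previous paragraph, $\mathcal M(\mu)$ is an entire multiple of $\Lambda(0,\tau_E\otimes\mu)$, understood as a product over the factors of $E$. By (\ref{bc}) and (\ref{tate}), $\mathcal M$ and $\mathcal M^*$ continue to the same entire function. It decreases rapidly in vertical strips, also as a function of the infinity type of $\mu$, because the archimedean Tate integrals do so away from their poles and the finite $L$-functions grow polynomially. The two sides of (\ref{voronoi}) are the integrals of this function over all $\mu$ with a fixed large positive, respectively negative, real part. A shift of contour proves (\ref{voronoi}), and summing over $y$ proves the proposition.
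\end{pf}

\section{Pairing of Mirabolic Series}\label{sec:pair}

In this section we unfold a mirabolic series one column at a time, and compute the pairing of two such series at each stage. Let $N$, $T$ and $K$ be the unit upper triangular, diagonal and standard maximal compact subgroups of $G$. Write $M=M_n$ and $g^\iota=(g^\top)^{-1}$. Let $N_j$ be the unipotent radical of the standard parabolic subgroup of type $(j,1,\dots,1)$. For $v\in V_j$ it has the character
\[
\theta_v(u)=\psi\bigl(\textstyle\sum_{i\le j}v_i\,u_{i,j+1}+\sum_{i>j}u_{i,i+1}\bigr).
\]
For $j=1$ and $v=1$ this is the usual generic character $\theta$ of $N$. We denote by $\delta_G$ and $\delta_M$ the modular characters of the upper triangular subgroups of $G$ and $M$, and normalize measures compatibly with the Iwasawa decomposition. The constructions below make sense both locally and adelically.

Let $\chi=(\eta\circ\deto)\,\nu$ be a character of $M$ as in (\ref{orb}), with $\eta$ one of the $\eta_i^{\pm1}$, and let $f\in\Sc(V_n\times G)$. Starting from $\chi_n=\chi$ and $f_n=f$, define $\chi_j=\chi_{j+1}|\detV{j}|$ on $M_j$, and
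\begin{multline}\label{fj}
f_j(v;g)=\iiint f_{j+1}\bigl(ze_{j+1}\kappa;\ \kappa^{-1}\diag(I_j,z)^{-1}u(\beta)g\bigr)\,\psi(-v\beta)\\
\times\chi_{j+1}\bigl(\diag(I_j,z)\kappa\bigr)\,|z|^{\lfloor j/2\rfloor}\,d\kappa\,d^*z\,d\beta.
\end{multline}
Here $v\in V_j$, $\kappa$ runs over $K\cap M_{j+1}$, and $\beta$ runs over all columns of length $j$. Put
\begin{equation}\label{Fj}
F_j(v;g)=\int_{M_j}f_j(vm;m^{-1}g)\,\chi_j(m)\,dm.
\end{equation}
The Iwasawa decomposition of $M_{j+1}$, followed by a linear change of variables in $\beta$, shows that
\begin{equation}\label{unfold}
F_j(v;g)=\int_{V_j^*}F_{j+1}(e_{j+1};u(b)g)\,\psi(-vb)\,db.
\end{equation}
If $\eta$ were automorphic, the sum of $F_n(v;g)$ over the nonzero rational $v$ would be the mirabolic series of \cite{BF}, and (\ref{unfold}) would be the steps of its unfolding. Convergence is supplied by the next lemma.

\begin{lem}\label{structure}
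For $u\in N_j$, $h\in G_j$, $t=(t_{j+1},\dots,t_n)$ and $\kappa\in K$,
\[
f_j\bigl(v;u\diag(h,t)\kappa\bigr)=\theta_v(u)\,\xi(\diag(I_j,t))\,
\Phi_j\Bigl(\frac v{t_{j+1}},\ h,\ \frac{t_{j+1}}{t_{j+2}},\dots,\frac{t_{n}}{t_{n+1}},\ \kappa\Bigr).
\]
Here $t_{n+1}=1$, $\xi=\chi\delta_G\delta_M^{-1}$, and $\Phi_j$ is a Schwartz--Bruhat function on the product of $V_j$, $G_j$, affine $(n-j)$-space and $K$. At a prime where $\chi$ is unramified and $f$ is the characteristic function of the integral points, so is $\Phi_j$.
\end{lem}

\begin{pf}
We use downward induction, starting from $\Phi_n(v,h,\kappa)=f(v;h\kappa)$. The equivariance under $N_j$ is clear from (\ref{fj}). Substitute $z=t_{j+1}/r$ in that formula, and replace $\beta$ by $\beta/z$. With $\xi'(z)=\chi_{j+1}(\diag(I_j,z))|z|^{-\lceil j/2\rceil}$, we obtain the factor $\xi'(t_{j+1})$ times
\begin{multline*}
\Phi_j(v,h,a,a',\kappa)=\iiint\Phi_{j+1}\bigl(ar^{-1}e_{j+1}\kappa',\ \kappa'^{-1}u(\beta)\diag(h,r),\ a',\ \kappa\bigr)\\
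\times\psi(-rv\beta)\,\xi'(r)^{-1}\chi(\kappa')\,d\kappa'\,d^*r\,d\beta,
\end{multline*}
where $a=t_{j+1}/t_{j+2}$ and $a'$ stands for the remaining ratios. The value of $\Phi_{j+1}$ here is a Schwartz--Bruhat function of $(a,\beta,h,r,a')$, with $r$ in the multiplicative group. This gives the assertions about $\Phi_j$. Lastly, $\xi'$ is the restriction of $\xi$ to the $(j+1)$-st diagonal entry.
\end{pf}

We abbreviate $F(g)=F_1(1;g)$. By the lemma, $F(ut\kappa)$ is $\theta(u)\xi(t)$ times a Schwartz--Bruhat function of $\kappa$ and the ratios $a_l=t_l/t_{l+1}$, $1\le l\le n$. Although $\chi$ is not automorphic, we may form the Poincar\'e series
\begin{equation}\label{P}
P(g)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}F(\gamma g).
\end{equation}
Since $|\det t|=\prod|a_l|^l$, the integral of $|F(t\kappa)|\,\|t\|^r|\det t|^\sigma$ over $T(\A)\times K$ is dominated by a product of convergent Tate integrals as soon as $\sigma$ is large in terms of $r$. The majorant can be chosen to change by a bounded factor under small right translations, and then this bound on the integral gives a pointwise bound. We conclude that (\ref{P}) converges absolutely, and that for any $r$ and all large $\sigma$,
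\begin{equation}\label{decay}
|\det g|^\sigma\sum_\gamma|F(\gamma g)|\ll\Bigl(\inf_{\gamma\in G(\Q)}\|\gamma g\|\Bigr)^{-r}.
\end{equation}
The data {\it dual} to $(f,\chi)$ are
\begin{equation}\label{dual}
\wt f(v;g)=\int_{V_n}f(v';g^\iota)\,\psi(-v'v^\top)\,dv',\qquad\wt\chi=\chi^{-1}|\detV{n}|.
\end{equation}
A tilde will mark the objects constructed from them.

Now take two factorizable adelic data $(f^1,\chi^1)$ and $(f^2,\chi^2)$, with $\chi^i=(\eta_i\circ\deto)\,\nu$. For $t=(t_{j+1},\dots,t_n)$ define a function on $Y_j$ by
\begin{equation}\label{Psi}
\Psi_j(y,v_1,v_2;t)=\int_G f_j^1\bigl(v_1;(\diag(y,t)g)^\iota\bigr)\,f_j^2(v_2;g)\,dg.
\end{equation}

\begin{lem}\label{schwartz}
Locally, $\Psi_j(\cdot\,;t)$ is a Schwartz--Bruhat function which depends continuously on $t$. For rational $t$ it lies in $\Sc(Y_j(\A))$, and the integral of the absolute value in {\rm(\ref{Psi})} is $O_r\bigl((\|x\|\,\|t\|)^{-r}\bigr)$ for every $r$, where $x=(y,v_1,v_2)$. The same bound holds if the $f_j^i$ are replaced by their Fourier transforms in $v_i$.
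\end{lem}

\begin{pf}
Write the two group arguments in (\ref{Psi}) as $u_i\diag(h_i,t^i)\kappa_i$. By lemma~\ref{structure}, the finite parts of the arguments of the $\Phi_j^i$ lie in a fixed compact set. If their archimedean parts have size $R\ge1$, the product of the $\Phi^i_j$ decreases faster than any power of $R$. It is thus enough to bound the heights of all the variables by $R^C$.

The ideles $t^i_l$ lie in a fixed compact set of finite adeles, and are $O(R^n)$ at infinity. Moreover
\begin{equation}\label{inK}
\diag(h_1,t^1)^\top u_1^\top\,\diag(y,t)\,u_2\diag(h_2,t^2)\in K.
\end{equation}
The leading minors $d_j,\dots,d_n$ of this matrix satisfy $|d_l|_v\le1$ and $|d_n|_v=1$ at every place, and $d_l/d_{l-1}=t_l^1\,t_l\,t_l^2$. For rational $t$, the product formula now shows that the $d_l$ have norm $\gg R^{-C}$, and hence so do the $t^i_l$. Together with the upper bounds at each place, this shows that all these ideles have height $\ll R^C$. So then do $t$ and the $v_i$. The top left block $h_1^\top yh_2$ of (\ref{inK}) has bounded entries and determinant $d_j$, which bounds $y$. Gaussian elimination in (\ref{inK}) bounds $u_1$ and $u_2$, and therefore $g$.

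This proves the estimate. The Fourier transforms have the same shape in the variables $h_i,t^i$, so the argument covers them as well. At a single place, with $t$ in a compact set, it applies without the product formula, and at the real place it also applies to all derivatives. If the data are unramified at $p$ and the $t_l$ are units, it shows that the integrand is the characteristic function of $Y_j(\Z_p)\times G(\Z_p)$.
\end{pf}

Let $I_j(x;t)=O(\Psi_j(\cdot\,;t),x)$ and $I_j^*(x;t)=O(\Psi_j^*(\cdot\,;t),x)$, where the orbital integrals are those of section~\ref{sec:sum} for the characters $\chi_j^i$. By (\ref{Fj}),
\begin{equation}\label{I}
I_j(y,v_1,v_2;t)=\int_G F_j^1\bigl(v_1;(\diag(y,t)g)^\iota\bigr)\,F_j^2(v_2;g)\,dg.
\end{equation}
For $j<n$, Fourier inversion in (\ref{unfold}) shows that $I^*_j(y,b_1,b_2;t)$ is given by the same integral with $F^i_{j+1}(e_{j+1};u(-b_i)\,\cdot\,)$ in place of $F^i_j(v_i;\,\cdot\,)$. Replacing $g$ by $u(b_2)g$, we find
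\begin{equation}\label{step}
I_j^*(x;t_{j+1},t')=I_{j+1}\bigl(\rho(x;t_{j+1});t'\bigr)
\end{equation}
whenever both triples are regular. For $j=n$, replacing $g$ by $g^\iota$ gives instead
\begin{equation}\label{top}
I_n^*(y,b_1,b_2)=\wt I_n(y^\iota,b_1^\top,b_2^\top).
\end{equation}
The map on triples in (\ref{top}) preserves $\Delta$ and positivity, and it inverts $D$. Lemma~\ref{schwartz} and (\ref{height}) justify the interchanges of integration. Let $T^+\subset T(\R)$ be the group of positive diagonal matrices.

\begin{prop}[Functional Equation of the Pairing]\label{pairing}
Suppose that the archimedean integral $\int_{G(\R)}F^1_\infty((tg)^\iota)F^2_\infty(g)\,dg$ vanishes for all $t\in T(\R)-T^+$. Then
\[
\int_{G(\Q)\backslash G(\A)}P^1(g^\iota)\,P^2(g)\,dg=\int_{G(\Q)\backslash G(\A)}\wt P^1(g^\iota)\,\wt P^2(g)\,dg.
\]
\end{prop}

\begin{pf}
Consider the following property of the archimedean component of $I_j$ or $I_j^*$: it vanishes at a regular $(x;t)$ unless $x$ is positive and all $t_l>0$. For $I_1$ this is our hypothesis. Proposition~\ref{summation} shows that $I_j$ has the property if and only if $I_j^*$ does. By (\ref{step}) and lemma~\ref{reindex}, $I_j^*$ has it if and only if $I_{j+1}$ does. Indeed, (\ref{step}) applies on a dense subset of either regular locus, the functions are continuous, and the regular points which are not positive form an open set. Using (\ref{top}), and then running the same equivalences downward for the dual data, we see that all the $I_j$, $I_j^*$, $\wt I_j$ and $\wt I_j^*$ have the property.

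Let $\mathcal G_j=\sum_t\Sigma(\Psi_j(\cdot\,;t))$, summed over $t\in(\Q^*)^{n-j}$. This converges absolutely by lemma~\ref{schwartz}. Proposition~\ref{summation} lets us replace $\Psi_j$ by $\Psi_j^*$. Only positive orbits contribute, and lemma~\ref{reindex} and (\ref{step}) match the resulting terms with those of $\mathcal G_{j+1}$. For $j=n$, (\ref{top}) matches them with the terms of $\wt{\mathcal G}_n$, since both $D$ and $\eta_1$ are inverted. Hence
\begin{equation}\label{chain}
\mathcal G_1=\mathcal G_2=\dots=\mathcal G_n=\wt{\mathcal G}_n=\dots=\wt{\mathcal G}_1.
\end{equation}

It remains to identify the two ends. By (\ref{decay}), the left hand side of the proposition converges absolutely, and it unfolds to
\[
\sum_{x\in N^\top(\Q)\backslash G(\Q)/N(\Q)}\ \int_{N_x(\Q)\backslash G(\A)}F^1((xg)^\iota)\,F^2(g)\,dg,\qquad N_x=N\cap x^{-1}N^\top x.
\]
The diagonal $x$ contribute $\mathcal G_1$. To treat the others, use a cutoff on $N(\R)$ to write
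\begin{equation}\label{Theta}
F^i_\infty(g)=\int_{N(\R)}\vartheta^i(ug)\,\theta(u)^{-1}du,\qquad
\Theta(x)=\int_{G(\R)}\vartheta^1((xg)^\iota)\,\vartheta^2(g)\,dg.
\end{equation}
When $\det x$ stays in a compact subset of $\R^*$, the upper bounds of lemma~\ref{structure} on the diagonal parts of $g$ and $(xg)^\iota$ imply lower bounds. So $\Theta$ becomes a Schwartz function after multiplication by a cutoff in $\det x$. The term belonging to $x$ vanishes unless $x$ is relevant in the sense of appendix~\ref{app:kl}, and then its archimedean factor is a multiple of the Kloosterman integral $\Omega(\Theta,x)$. This is zero for nondiagonal $x$, by lemma~\ref{singular} and the property of $I_1$ above. Since $\wt I_1$ has the same property, the right hand side of the proposition equals $\wt{\mathcal G}_1$.
\end{pf}

The hypothesis of the proposition concerns $F$ rather than $f$. To satisfy it we need to know that $F$ can be prescribed.

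\begin{lem}\label{prescribe}
Let $v$ be a place and $\vartheta\in C_c^\infty(G(\Q_v))$. For any given $\chi$, there is a local datum $f$ such that $F(g)=\int_N\vartheta(ug)\,\theta(u)^{-1}du$.
\end{lem}

\begin{pf}
Let $H_j$ be the product of $N_j$ with the stabilizer of $e_j$ in $M_j$. The functions $F_j(e_j;\cdot)$ transform on the left by a character of $H_j$. Let $\Sc_j$ be the Schwartz induction of this character to $G$; see \cite{CS} for the real case. The prescribed function lies in $\Sc_1$.

Both $H_j$ and $H_{j+1}$ lie in $M_jN_j$, with quotients $V_j-\{0\}$ and $V_j^*$. By induction in stages, $\Sc_j$ and $\Sc_{j+1}$ are induced from the representations of $M_jN_j$ on $\Sc(V_j-\{0\})$ and $\Sc(V_j^*)$. The map (\ref{unfold}) is induced from the Fourier transform $\Sc(V_j^*)\simeq\Sc(V_j)$, and extension by zero embeds $\Sc(V_j-\{0\})$ in $\Sc(V_j)$. So every element of $\Sc_j$ comes from an element of $\Sc_{j+1}$. Likewise $\Sc_n$ is contained in the representation induced from $\Sc(V_n)$, which by (\ref{Fj}) is the space of all $F_n$.
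\end{pf}

\section{Analytic Continuation and Functional Equation}\label{sec:cont}

We now extract the contribution of a single representation from proposition~\ref{pairing}. Twisting $\pi$ by an imaginary power of $|\det|$ only shifts $s$, so we may assume that its central character is trivial on $\R_{>0}$. Let $c_n=\frac12$ for even $n$ and $c_n=0$ for odd $n$, so that $\delta_G^{1/2}\delta_M^{-1}=|\deto/\dete|^{c_n}$. For a parameter $w\in\C$ we take
\begin{equation}\label{chi}
\chi=(\eta\circ\deto)\,\Bigl|\frac{\deto}{\dete}\Bigr|^{w-c_n},\quad\text{whence}\quad
\wt\chi=(\eta^{-1}\circ\deto)\,\Bigl|\frac{\deto}{\dete}\Bigr|^{\frac12-w-c_n}|\det|^{\frac12}.
\end{equation}
Outside $S$, let $f$ be the characteristic function of the integral points.

Let $\phi\in\pi$ have Whittaker function $\prod W_v$ with respect to $\theta^{-1}$. For $\operatorname{Re}s$ large,
\begin{equation}\label{zeta}
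\begin{gathered}
\int_{G(\Q)\backslash G(\A)}P(g)\,\phi(g)\,|\det g|^s\,dg=\prod_v\zeta_v(s,W_v),\\
\zeta_v(s,W)=\int_{N(\Q_v)\backslash G(\Q_v)}F_v(g)\,W(g)\,|\det g|^s\,dg.
\end{gathered}
\end{equation}
For $p\notin S$, lemma~\ref{structure} shows that $F_p(\diag(p^{\mu_1},\dots,p^{\mu_n}))$ is the value of $\xi$ if $\mu$ is a partition, and zero otherwise. We insert the Casselman--Shalika formula and use Littlewood's identity for Schur polynomials \cite[\S I.5]{Mac},
\[
\sum_\mu s_\mu(x)\,a^{\mu_1+\mu_3+\cdots}\,b^{\mu_2+\mu_4+\cdots}=\prod_i(1-ax_i)^{-1}\prod_{i<j}(1-abx_ix_j)^{-1},
\]
with $a=\eta_p(p)p^{-s-w}$ and $b=p^{w-s}$. For the normalized spherical vector the result is
\begin{equation}\label{unram}
\zeta_p(s,W_p)=L(s+w,\pi_p\otimes\eta_p)\,L(2s,\Ext\pi_p\otimes\eta_p).
\end{equation}

We regard $\zeta_v(s)=\zeta_v(s,\cdot)$ as a vector in $\wt\pi_v$. On $L^2(G(\Q)\R_{>0}\backslash G(\A))$ consider the bilinear form $\langle\phi_1,\phi_2\rangle=\int\phi_1(g^\iota)\phi_2(g)\,dg$. The involution $\iota$ carries $\wt\pi$ to $\pi$, so this form is nondegenerate on $\wt\pi$. It is invariant under the pairs $(g^\iota,g)$, and it factors into local forms with the same invariance. Set
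\begin{equation}\label{Z}
\begin{gathered}
B_v(s)=\langle\zeta_v^1(s),\zeta_v^2(s)\rangle_v\,,\\
Z(s)=L^S(s+w,\pi\times\tau)\,L^S(2s,\Ext\pi\otimes\tau)\prod_{v\in S}B_v(s).
\end{gathered}
\end{equation}
Define $\wt B_v$ in the same way from the dual data and the cusp forms $\phi(g^\iota)$. In view of (\ref{chi}), the dual function is
\[
\wt Z(s)=L^S(1+s-w,\wt\pi\times\wt\tau)\,L^S(1+2s,\Ext\wt\pi\otimes\wt\tau)\prod_{v\in S}\wt B_v(s).
\]

\begin{prop}\label{entire}
Under the hypothesis of proposition~\ref{pairing}, $Z$ and $\wt Z$ extend to entire functions, bounded in vertical strips, and $Z(s)=\wt Z(-s)$.
\end{prop}

\begin{pf}
Identify $z>0$ with the positive real scalar matrix of determinant $z$, and put $P_s(g)=\int_0^\infty P(zg)\,|\det zg|^s\,d^*z$. By (\ref{decay}), this is a square integrable function of $s$, with values in $L^2$, on every line $\operatorname{Re}s=\sigma\gg0$. We may translate $f^2$ by $z$, and apply to it an element $h$ of the spherical Hecke algebra outside $S$, without affecting the hypothesis. Combining $h$ with central translations, we let it act through elements of $G(\A)$ with $|\det|=1$. Proposition~\ref{pairing} and Parseval's formula give
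\begin{equation}\label{parseval}
\int_{\operatorname{Re}s=\sigma}\langle P^1_s,\,hP^2_s\rangle\,z^{-s}\,ds=\int_{\operatorname{Re}s=\sigma}\langle\wt P^1_s,\,h^\iota\wt P^2_s\rangle\,z^{s}\,ds.
\end{equation}

The operators $h$ form a commutative self-adjoint algebra of bounded operators. Each side of (\ref{parseval}) is the integral of $h$ against a finite complex measure on the spectrum of this algebra. By the Stone--Weierstrass theorem the two measures are equal. We compare their masses at the eigencharacter of $\wt\pi$. By the spectral decomposition \cite{MW1,MW2}, multiplicity one, and the classification theorem \cite{JS}, this eigencharacter occurs only in $\wt\pi$. The projections of the $P^i_s$ to $\wt\pi$ are given by (\ref{zeta}) and (\ref{unram}), so
\begin{equation}\label{mellin}
\int_{\operatorname{Re}s=\sigma}Z(s)\,z^{-s}\,ds=\int_{\operatorname{Re}s=\sigma}\wt Z(s)\,z^{s}\,ds.
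\end{equation}
Both integrals converge absolutely and are independent of $\sigma\gg0$. Their common value is therefore $O(\min(z,z^{-1})^{\sigma})$ for every $\sigma$. Its Mellin transform is entire and bounded in vertical strips, and continues both $2\pi i\,Z(s)$ and $2\pi i\,\wt Z(-s)$.
\end{pf}

\begin{pf}[Proof of theorem~\ref{partial}]
Fix $s_0\in\C$, and choose $w$ so that $L^S(s+w,\pi\times\tau)$ is finite and nonzero at $s_0$. For $v\in S$, use lemma~\ref{prescribe} to choose data coming from functions $\vartheta^1_v,\vartheta^2_v\in C_c^\infty(G(\Q_v))$. If $\ell$ denotes the Whittaker functional of $\pi_v$, then
\[
\zeta^i_v(s)=\int_{G(\Q_v)}\vartheta^i_v(g)\,|\det g|^s\,\wt\pi_v(g^{-1})\ell\,dg.
\]
Thus $B_v$ is entire. At a finite place the vectors $\zeta^i_v(s_0)$ are arbitrary, so we can arrange that $B_v(s_0)\ne0$. At the real place, with $\Theta$ as in (\ref{Theta}),
\[
B_\infty(s)=J(\Theta\,|\det|^{-s}),\qquad J(\Theta)=\langle\ell,\wt\pi_\infty(\Theta)\ell\rangle_\infty.
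\]
Lemma~\ref{bessel} provides a test function $\Theta_0$ supported in $N^\top T^+N$ such that $J(\Theta_0|\det|^{-s_0})\ne0$. Take $\vartheta^2(g)=\Theta_0(g^{-1})$, and let $\vartheta^1$ approximate the delta function at the identity. Then $B_\infty(s_0)\neq0$, and $\Theta$ is supported in $N^\top T^+N$, so the hypothesis of proposition~\ref{pairing} holds. By (\ref{Z}) and proposition~\ref{entire}, $L^S(2s,\Ext\pi\otimes\tau)$ is meromorphic on $\C$ and holomorphic at $s_0$. As $s_0$ was arbitrary, it is entire.

For the symmetric square we use (\ref{parseval}) on $GL(2n)$. The continuous spectrum contains the representations $\Pi_t=\pi|\det|^{it}\boxplus\pi|\det|^{-it}$, $t>0$. By \cite{JS}, their eigencharacters are distinct and occur nowhere else in the spectrum. We restrict the two equal measures to the curve formed by the eigencharacters of the $\wt\Pi_t$, and compare their densities with respect to $dt$. By (\ref{decay}), the formula (\ref{zeta}) is valid for the Eisenstein series in $\Pi_t$, whose Whittaker coefficient is nonzero and factorizable \cite{Sha}. Hence (\ref{mellin}) holds for $\Pi_t$, for almost every $t$.

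We may take the exceptional set of $t$ to be the same for countably many $\sigma$, for a countable dense set of $z$, and for a countable dense family of test functions of the kind used above. Fix a $t$ outside this set for which $\Pi_{t,\infty}$ satisfies (\ref{maass}); this excludes only finitely many more values. The preceding argument now continues $L^S(s,\Ext\Pi_t\otimes\tau)$ meromorphically. That function equals
\[
L^S(s,\Sym\pi\otimes\tau)\prod_{l=-1}^{1}L^S(s+2ilt,\Ext\pi\otimes\tau),
\]
and the last three factors have already been continued.
\end{pf}

To complete the proof of theorem~\ref{main} we must identify the local factors at the places in $S$. For this we recall what is known when $\eta$ is trivial. Iterating (\ref{unfold}) gives
\begin{equation}\label{BFint}
\zeta_v(s,W)=\int_G\int_{(N\cap M)\backslash M}f(e_nm;g)\,W(mg)\,\chi(m)\,|\det mg|^s\,dm\,dg,
\end{equation}
so that (\ref{zeta}) is the Bump--Friedberg integral. We use three results.
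\begin{enumerate}
\item[(a)] The integral (\ref{zeta}) continues meromorphically, and equals the integral for $\wt f$ and $\phi(g^\iota)$ at $-s$. This is Poisson summation on $V_n$ \cite{BF}.
\item[(b)] At a prime $p$, the quotients of the integrals (\ref{BFint}) by the right hand side of (\ref{unram}) lie in $\C[p^{\pm s},p^{\pm w}]$, and generate the unit ideal of $\C(p^{-w})[p^{\pm s}]$. One of the integrals is identically $1$. This is Matringe's theorem \cite{Mat}; his variable $t$ is $w-\frac12$.
\item[(c)] The functions $\Lambda(s,\pi)$, $\Lambda(s,\Ext\pi)$ and $\Lambda(s,\pi\times\tau)$ satisfy their functional equations with Langlands' local factors \cite{Sha,CST}.
\end{enumerate}
Local functional equations for (\ref{BFint}) are also the subject of the recent preprint \cite{JLS}, which we shall not need.

\medskip
\begin{pf}[Proof of theorem~\ref{main}]
For the moment let $\eta$ be trivial. Let $\prod\wt W_v$ be the Whittaker function of $\phi(g^\iota)$. Varying the data in (a) at one prime $p\in S$, we see that
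\begin{equation}\label{localFE}
\wt\zeta_v(-s,\wt W_v)=R_v(s,w)\,\gamma(s+w,\pi_v,\psi_v)\,\gamma(2s,\Ext\pi_v,\psi_v)\,\zeta_v(s,W_v)
\end{equation}
for $v=p$, with a rational function $R_p$ of $p^{-s}$ and $p^{-w}$ which is independent of the data. By (b), the normalized integrals on either side have no common factor in $\C[p^{\pm s},p^{\pm w}]$. Hence $R_p$ is a monomial. Put $R_\infty=\prod_{p\in S}R_p^{-1}$. Then (a) and (c) show that (\ref{localFE}) holds also for $v=\infty$, by meromorphic continuation, whenever $F_\infty$ has compact support modulo $N$. Each $R_v$ is the exponential of an affine function of $(s,w)$.

Now return to $\eta_1$ and $\eta_2$. As $\tau$ has level one, $k$ is even and $\eta_{1,v}=\eta_{2,v}^{-1}=|\cdot|_v^{a_v}$ at every place, for some $a_v\in\C$. Locally, inserting $\eta_{i,v}$ amounts to shifting $(s,w)$ by $\pm\frac12(a_v,a_v)$. The two shifts cancel in the product of the two factors $R_v$. So (\ref{localFE}) and (\ref{mult}) give
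\[
\wt B_v(-s)=R_v(s,w)^2\,\gamma(s+w,\pi_v\times\tau_v,\psi_v)\,\gamma(2s,\Ext\pi_v\otimes\tau_v,\psi_v)\,B_v(s).
\]
Substitute this in $Z(s)=\wt Z(-s)$, for the data chosen in the proof of theorem~\ref{partial}. The $B_v$ cancel, the product of the $R_v$ is $1$, and the Rankin--Selberg factors cancel by (c). What remains is the functional equation of the theorem.

Next fix $s_0$. Choose $w$ of large real part and outside the countable set of values at which (b) allows a common zero, for some $p\in S$ and either shift. For $p\in S$ and $i=1,2$, the vectors
\[
\frac{\zeta_p^i(s)}{L(s+w,\pi_p\otimes\eta_{i,p})\,L(2s,\Ext\pi_p\otimes\eta_{i,p})}
\]
are entire in $s$. As $f^i_p$ varies, their values at $s_0$ form a nonzero invariant subspace of $\wt\pi_p$, and hence all of it. We can therefore choose the data so that the pairing of these two vectors is nonzero at $s_0$. With the archimedean data chosen as before, proposition~\ref{entire} shows that the Euler product of $L(2s,\Ext\pi\otimes\tau)$ over all primes is holomorphic at $s_0$. It is thus entire. The factor (\ref{gamma}) has no poles in $\operatorname{Re}s\ge\frac12$, and the same argument applies to $\wt\pi$. By the functional equation, $\Lambda(s,\Ext\pi\otimes\tau)$ is entire.

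Finally, fix a vertical strip, and take $\operatorname{Re}w$ so large that $L^S(s+w,\pi\times\tau)$ is bounded away from zero near it. For compactly supported $\vartheta^i_v$, the $B_v$ are entire functions of exponential type. The minimum modulus theorem and the boundedness of $Z$ show that $\Lambda$ has finite order in the strip. It is bounded on lines far to the right and to the left, so the Phragm\'en--Lindel\"of principle completes the proof.
\end{pf}

\appendix

\section{Kloosterman integrals and Bessel distributions on $GL(n,\R)$}

This appendix contains the two archimedean facts used above. All groups here are groups of real points.

\subsection{Singular Kloosterman integrals}\label{app:kl}

The group $N\times N$ acts on $n\times n$ matrices by $x\mapsto u_1^\top xu_2$. An invertible $x$ is {\it relevant} if $\theta(u_1u_2)$ is trivial on its stabilizer. For a Schwartz function $\Theta$ we then let $\Omega(\Theta,x)$ be the integral of $\Theta(u_1^\top xu_2)\theta(u_1u_2)$ over the orbit. The relevant orbits are represented by the matrices $\diag(z_1w_{n_1},\dots,z_rw_{n_r})$, where $z_i\in\R^*$ and $w_m$ is the $m\times m$ matrix with ones on the antidiagonal \cite{Jac}. Up to a positive constant,
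\begin{equation}\label{omega}
\Omega(\Theta,zw_n)=\int\Theta(x)\,\psi\Bigl(z^{-1}\sum_{a+b=n+2}x_{ab}\Bigr)\,dx,
\end{equation}
integrated over the matrices with $x_{ab}=0$ for $a+b\le n$ and $x_{ab}=z$ for $a+b=n+1$.

Call a Schwartz function on the space of all $n\times n$ matrices $\psi$-{\it null} if $\Omega(\Theta,t)=0$ for all $t\in T$. Let $\widehat\Theta(X)=\int\Theta(Y)\psi(-\Tr XY)\,dY$. Jacquet's inversion formula, proved over $\R$ in \cite{AG}, expresses the regular Kloosterman integrals of $\widehat\Theta(w_nXw_n)$ for the character $\overline\psi$ in terms of those of $\Theta$. In particular,
\begin{equation}\label{inversion}
\text{if $\Theta$ is $\psi$-null, then $X\mapsto\widehat\Theta(w_nXw_n)$ is $\overline\psi$-null.}
\end{equation}
The following lemma is a one-sided form of the density theorem of \cite{AG}.

\begin{lem}\label{singular}
Let $\Theta\in\Sc(G)$, and suppose that $\Omega(\Theta,t)=0$ for all $t\in T-T^+$. Then $\Omega(\Theta,x)=0$ for every relevant $x$ outside $N^\top TN$.
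\end{lem}

\begin{pf}
We first prove the following claim by induction on $n\ge2$, for $\psi$ and $\overline\psi$ simultaneously: if $\Theta$ is a Schwartz function on all matrices and $\Omega(\Theta,t)=0$ whenever $t_1<0$, then $\Omega(\Theta,zw_n)=0$. In particular the last integral vanishes for null functions, as it trivially does when $n=1$.

For $a<0$ the function
\[
\Theta_a(Y)=\iint\Theta\begin{pmatrix}a&c\\b&Y+a^{-1}bc\end{pmatrix}\psi\Bigl(\frac{b_1+c_1}a\Bigr)\,db\,dc
\]
of an $(n-1)\times(n-1)$ matrix $Y$ is $\psi$-null. Let $\Theta^\sharp$ be the Fourier transform of $\Theta$ in its bottom right block. Then
\[
\widehat\Theta_a(X)=\iint\Theta^\sharp(a,b,c,X)\,\psi\Bigl(\frac{b_1+c_1+cXb}{a}\Bigr)\,db\,dc.
\]
Let $\mathcal X$ be the affine space of matrices with $X_{il}=0$ for $i+l>n$ and $X_{il}=-1/z$ for $i+l=n$. By (\ref{inversion}), the induction hypothesis and (\ref{omega}),
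\begin{equation}\label{zero}
\int_{\mathcal X}\widehat\Theta_a(X)\,\psi\Bigl(z\sum_{i+l=n-1}X_{il}\Bigr)\,dX=0.
\end{equation}
For every $X\in\mathcal X$, the quadratic phase $b_1+c_1+cXb$ has the same critical point $b^\top=c=ze_{n-1}$. Its critical value, Hessian determinant and signature are also independent of $X$. Stationary phase gives
\[
\widehat\Theta_a(X)=c(a)\,\bigl(\Theta^\sharp(0,ze_{n-1}^\top,ze_{n-1},X)+o(1)\bigr)\qquad(a\to0^-),
\]
with $c(a)\ne0$ independent of $X$. The bracket is bounded by the $L^1$ norm of the Fourier transform of $\Theta^\sharp$ in $(b,c)$, which decreases rapidly in $X$. So we may divide (\ref{zero}) by $c(a)$ and pass to the limit. By Fourier inversion in the free entries of $X$, the limit is (\ref{omega}). This proves the claim.

Now let $x=\diag(z_1w_{n_1},\dots,z_rw_{n_r})$, with some $n_i\ge2$. Multiply $\Theta$ by a cutoff in the leading minors of orders $n_1,n_1+n_2,\dots,n$, equal to $1$ at $x$; these minors are invariant. Then integrate on both sides against $\theta$ over the unipotent radical of type $(n_1,\dots,n_r)$. The result is a Schwartz function on $\prod GL(n_l)$ whose regular Kloosterman integrals vanish outside $T^+$. Applying the claim in the $i$-th block, we find that its integral vanishes when this block is $z_iw_{n_i}$ and the others are arbitrary invertible diagonal matrices. The function obtained on the remaining blocks is therefore null, and we apply the claim to each of them in turn.
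\end{pf}

\subsection{Bessel distributions on the positive cell}

Let $V$ be the space of smooth vectors of an irreducible unitary representation $\pi_\infty$ satisfying (\ref{maass}). Note that this condition passes to the contragredient. Let $\ell$ be a nonzero distribution vector on which $N$ acts by a generic character, and let $\ell'$ be a nonzero continuous Whittaker functional on $V$ for $N^\top$.

\begin{lem}\label{bessel}
The distribution $J(\Theta)=\ell'(\pi_\infty(\Theta)\ell)$ does not vanish identically on $N^\top T^+N$.
\end{lem}

\begin{pf}
The functions $W_v(t)=\ell'(\pi_\infty(t)v)$, $v\in V$, have asymptotic expansions as $t\in T^+$ tends to infinity along the rays on which the roots of $N^\top$ tend to $0$. The terms are characters of $T^+$ times polynomials in $\log t$, and depend continuously on $v$ \cite[\S15.2]{Wal}.

These expansions are not all zero. Indeed, the Harish-Chandra module of $V$ has finitely many generators $v_i$ over the enveloping algebra of $N^\top$. That algebra acts on the $W_v$ through multiplication by polynomials in the simple roots. Along a ray, the vector $(W_{v_i})$ is therefore a nonzero solution of a linear differential system with bounded coefficients, and cannot decay faster than exponentially.

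Choose a leading exponent, and a nonzero coefficient of highest degree in $\log t$. This coefficient is a continuous functional $\ell_0\ne0$ on $V$, which is $N^\top$-invariant and transforms by a character of $T^+$. Decompose it under the finite group of diagonal sign matrices. Each nonzero component embeds $V$ in a principal series representation. Comparing infinitesimal characters, we see that its continuous parameter is a permutation of $(\lambda_j)$, and it is the same for all components. No difference $\lambda_i-\lambda_j$ is a nonzero integer, so this principal series is irreducible \cite{SpV}. By the Langlands classification, its inducing characters are a permutation of those in (\ref{maass}). The condition in (\ref{maass}) now determines their signs. Hence there is only one component, and $\ell_0$ transforms by a character of all of $T$.

Suppose that $J$ vanishes on $N^\top T^+N$, and let $\Theta$ be supported there. This set is stable under left translation by $T^+$, so $W_v=0$ on $T^+$ for $v=\pi_\infty(\Theta)\ell$. Thus the distribution $\Theta\mapsto\ell_0(\pi_\infty(\Theta)\ell)$ vanishes on $N^\top T^+N$, and by its $T$-equivariance on the whole open Bruhat cell. It is a Whittaker distribution on the flag variety, and such a distribution is determined by its restriction to the open cell \cite{CHM}. So it is zero. But the vectors $\pi_\infty(\Theta)\ell$ are dense in $V$, and $\ell_0\ne0$. This contradiction proves the lemma.
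\end{pf}

\end{document}
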